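# On spectral gap rigidity and the realization problem for $\mathrm{Out}(M)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the outer automorphism group of a full factor has a neighborhood of the identity that embeds uniformly into a Hilbert space. It follows that not every Polish group is the outer automorphism group of a factor with separable predual. Neither $c_0$ nor $\mathrm{Homeo}_+[0,1]$ is one, the latter not even as an abstract group.

## 1. Introduction

A factor $M$ with separable predual is called *full* if $\mathrm{Int}(M)$ is closed in $\mathrm{Aut}(M)$. For II$_1$ factors this means that $M$ is non-Gamma [C74]. The quotient $\mathrm{Out}(M)$ is then a Polish group, and the realization problem asks which Polish groups arise in this way. Full II$_1$ factors have been constructed with $\mathrm{Out}(M)$ equal to any prescribed second countable group that is compact abelian [IPP08], compact [FV08], discrete [V08] and, more recently, locally compact [V24]. See also [PV10], [De15], and [NV26] for type III$_1$. These results leave open whether every Polish group occurs. To our knowledge, no obstruction had been found.

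We show that the answer is negative. For any full factor $M$, some neighborhood of the identity in $\mathrm{Out}(M)$ embeds uniformly into a Hilbert space (Theorem 4.1). So a Banach space that embeds into $\mathrm{Out}(M)$ as a topological group has finite cotype, which rules out $c_0$ and $C[0,1]$. We also show that every homomorphism from $\mathrm{Homeo}_+[0,1]$ to $\mathrm{Out}(M)$ is trivial, and deduce that this group is not the outer automorphism group of any factor with separable predual. The restrictions on Banach spaces and on homomorphisms hold as well for $\mathrm{Aut}(M)/\overline{\mathrm{Int}(M)}$ when $M$ is one of the McDuff factors considered by Popa in [P09].

The inclusion $\mathrm{Aut}(M)\subset\mathcal U(L^2M)$ does not by itself give such restrictions, since every abelian Polish group is a quotient of a closed subgroup of $\mathcal U(\ell^2)$ [GP03]. The obstruction is also necessarily local. Indeed, $\mathrm{Out}(M)$ can contain a non-trivial closed abelian subgroup that has no non-trivial unitary representation (Proposition 3.4).

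The method comes from Popa's computation of $\chi(M)$ in [P09]. There, spectral gap turns pointwise information on automorphisms into information that is uniform on a subfactor, uniform closeness yields an intertwining unitary, and an inductive limit leads back to $M$. We apply these steps to pairs of automorphisms. The first shows that lifts of outer classes close to the identity are unique up to a small uniform error. The second shows that arbitrarily small distances between outer classes are detected by displacements much larger than this error. A convexity argument then removes the error.

## 2. Spectral gap and distances between automorphisms

All factors, other than ultrapowers, have separable predual. In this section $M$ is a II$_1$ factor and $\omega$ is a free ultrafilter on $\mathbb N$. We give $\mathrm{Aut}(M)$ the topology of pointwise $\|\cdot\|_2$-convergence and put
$$\mathcal G(M)=\mathrm{Aut}(M)/\overline{\mathrm{Int}(M)}.$$
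This is a Polish group, equal to $\mathrm{Out}(M)$ when $M$ is non-Gamma.

*2.1. Definition.* Following [P09], a subfactor $N\subset M$ has *spectral gap* in $M$ if for each $\varepsilon>0$ there are a finite set $F\subset\mathcal U(N)$ and $\delta>0$ such that, for $x\in M$,
$$\max_{v\in F}\|[x,v]\|_2\le\delta\|x\|_2\ \Longrightarrow\ \|x-E_{N'\cap M}(x)\|_2\le\varepsilon\|x\|_2 .$$
In this case $N'\cap M^\omega=(N'\cap M)^\omega$ ([P09, 2.2]). We call $M$ a *spectral gap limit* if it is generated by an increasing sequence of subfactors $N_n$ such that each $N_n$ has spectral gap in $M$ and each $N_n'\cap M$ is a factor.

By [C76], a non-Gamma factor is a spectral gap limit, with $N_n=M$. By [P09, 3.2], so are the factors $Q\overline\otimes R$ with $Q$ non-Gamma, infinite tensor products of non-Gamma factors, and the enveloping factors of finite depth inclusions of non-Gamma factors.

For $F\subset M$ finite and $\theta,\theta'\in\mathrm{Aut}(M)$, set
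$$\rho_F(\theta,\theta')=\max_{x\in F}\|\theta(x)-\theta'(x)\|_2,\qquad d_F(\theta,\theta')=\inf_{u\in\mathcal U(M)}\rho_F(\theta,\mathrm{Ad}(u)\theta').$$

**2.2. Lemma.** *Each $d_F$ defines a left invariant pseudometric on $\mathcal G(M)$. The sets $\{g\mid d_F(g,e)<\delta\}$ form a basis of open neighborhoods of $e$, even if $F$ is restricted to a $\|\cdot\|_2$-dense subset of $M$.*

*Proof.* Automorphisms are $\|\cdot\|_2$-isometric, so $\rho_F$ is left invariant. Hence $d_F(\theta,\theta')$ is the $\rho_F$-distance between the cosets of $\theta$ and $\theta'$ under the normal subgroup $\overline{\mathrm{Int}(M)}$, which acts isometrically. This gives the first assertion. The set $\{g\mid d_F(g,e)<\delta\}$ is the image of the basic neighborhood $\{\theta\mid\rho_F(\theta,\mathrm{id})<\delta\}$. Finally, moving the elements of $F$ by at most $\eta$ changes $d_F$ by at most $2\eta$. $\square$

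The next lemma is a two-variable form of [P09, 2.5(a)]. Its point is that $F_0$ and $\delta_0$ do not depend on $y$.

**2.3. Lemma.** *Let $N\subset M$ have spectral gap. There are a finite set $F_0\subset\mathcal U(N)$ and $\delta_0>0$ with the following property. Suppose $\theta,\theta'\in\mathrm{Aut}(M)$ and $y\in\mathcal U(N)$ satisfy*
$$\rho_{F_0}(\theta,\mathrm{id})<\delta_0,\qquad\rho_{F_0}(\theta',\mathrm{id})<\delta_0,\qquad d_{F_0\cup\{y\}}(\theta,\theta')<\delta_0 .$$
*Then $\|\theta(y)-\theta'(y)\|_2\le 1/4$.*

*Proof.* Take $F_0$ and $\delta_0\le 1/12$ such that the implication in 2.1 holds with $F=F_0$, $\delta=3\delta_0$ and $\varepsilon=1/12$. Choose $u\in\mathcal U(M)$ with $\rho_{F_0\cup\{y\}}(\theta,\mathrm{Ad}(u)\theta')<\delta_0$.

Since $\rho_{F_0}(\theta,\theta')<2\delta_0$, we get $\|[u,\theta'(x)]\|_2<3\delta_0$ for $x\in F_0$. So the unitary $v=\theta'^{-1}(u)$ lies within $1/12$ of $N'\cap M$. Therefore $\|[u,\theta'(y)]\|_2=\|[v,y]\|_2\le 1/6$, and
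$$\|\theta(y)-\theta'(y)\|_2\le\|\theta(y)-u\theta'(y)u^*\|_2+\|[u,\theta'(y)]\|_2\le\delta_0+1/6\le1/4 .\qquad\square$$

We now run the argument of [P09, 2.4] in the ultrapower. The minimal vector technique goes back to [Ch79]. Related uniform estimates for full factors appear in [J82] and [Ma20].

**2.4. Lemma.** *Assume that $N\subset M$ has spectral gap and that $N'\cap M$ is a factor. Let $(v_k)_{k\ge1}$ be $\|\cdot\|_2$-dense in $\mathcal U(N)$. For every finite $F\subset N$ and $\delta>0$ there is $n$ such that, for all $\theta,\theta'\in\mathrm{Aut}(M)$,*
$$\max_{k\le n}\|\theta(v_k)-\theta'(v_k)\|_2\le1\ \Longrightarrow\ d_F(\theta,\theta')<\delta .$$

*Proof.* By left invariance we may take $\theta'=\mathrm{id}$. If the statement fails, there are $\theta_n$ with $\|\theta_n(v_k)-v_k\|_2\le1$ for $k\le n$ and $d_F(\theta_n,\mathrm{id})\ge\delta$. Let $\Theta=(\theta_n)_n\in\mathrm{Aut}(M^\omega)$. For every $v\in\mathcal U(N)$ we have $\|\Theta(v)-v\|_2\le1$, that is, $\mathrm{Re}\,\tau(\Theta(v)v^*)\ge1/2$.

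Let $K\subset M^\omega$ be the $\|\cdot\|_2$-closed convex hull of $\{\Theta(v)v^*\mid v\in\mathcal U(N)\}$, and let $w$ be its element of minimal $\|\cdot\|_2$-norm. Then $\mathrm{Re}\,\tau(w)\ge1/2$, so $w\ne0$. The isometries $z\mapsto\Theta(v)zv^*$ preserve $K$, so they fix $w$. Thus $\Theta(x)w=wx$ for all $x\in N$.

Let $C$ be the relative commutant of $\{\mathrm{diag}(\Theta(x),x)\mid x\in N\}$ in $M_2(M^\omega)$. It contains $e_{11}$, $e_{22}$ and $w\otimes e_{12}$. Its two diagonal corners are $\Theta(N'\cap M^\omega)$ and $N'\cap M^\omega=(N'\cap M)^\omega$, which are factors. So a central element of $C$ has the form $\lambda e_{11}+\mu e_{22}$, and commutation with $w\otimes e_{12}$ forces $\lambda=\mu$.

Hence $C$ is a finite factor. The projections $e_{11}$ and $e_{22}$ have the same trace, so they are equivalent in $C$. This gives a unitary $u\in M^\omega$ with $\Theta(x)=uxu^*$ for $x\in N$. Writing $u=(u_n)_n$ with $u_n\in\mathcal U(M)$, we get $\lim_\omega\rho_F(\theta_n,\mathrm{Ad}\,u_n)=0$, a contradiction. $\square$

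The last lemma of this section is a variant of the Chebyshev center constructions used in the theory of uniform retracts (cf. [L64]).

**2.5. Lemma.** *Let $(X,d)$ be a pseudometric space and $f$ a map from $X$ to the unit ball of a Hilbert space $\mathcal H$. Assume that $\|f(a)-f(b)\|\le\eta$ whenever $d(a,b)<r$. Then there is $\tilde f:X\to\mathcal H$ such that, for all $a,b\in X$,*
$$\|\tilde f(a)-f(a)\|\le\eta,\qquad\|\tilde f(a)-\tilde f(b)\|^2\le\tfrac4r\,d(a,b).$$

*Proof.* For $a\in X$ and $\xi\in\mathcal H$, put
$$\varphi_a(\xi)=\sup_{b\in X}\Big(\|\xi-f(b)\|^2-\tfrac4r\,d(a,b)\Big).$$
The function $\varphi_a(\xi)-\|\xi\|^2$ is a supremum of real affine $2$-Lipschitz functions, so it is convex and Lipschitz. Thus $\varphi_a$ has a unique minimizer $\tilde f(a)$, and
$$\varphi_a(\xi)\ge\varphi_a(\tilde f(a))+\|\xi-\tilde f(a)\|^2,\qquad\forall\xi\in\mathcal H .$$
Add this inequality for $\xi=\tilde f(b)$ to the one with $a$ and $b$ interchanged. Since $|\varphi_a-\varphi_b|\le\frac4r d(a,b)$, we obtain the second estimate.

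In the supremum defining $\varphi_a(f(a))$, the terms with $d(a,b)<r$ are at most $\eta^2$ and the others are at most $0$. Hence
$$\|\tilde f(a)-f(a)\|^2\le\varphi_a(\tilde f(a))\le\varphi_a(f(a))\le\eta^2 .\qquad\square$$

## 3. A local embedding and examples

**3.1. Proposition.** *Let $N$ be a subfactor with spectral gap of a* II$_1$ *factor $M$, with $N'\cap M$ a factor. There are an open neighborhood $U$ of $e$ in $\mathcal G(M)$ and a bounded map $\Phi$ from $U$ to a Hilbert space with the following properties, where $g,h$ range over $U$.*

*(a) For every $\varepsilon>0$ there are a finite $F\subset N$ and $\delta>0$ such that $d_F(g,h)<\delta$ implies $\|\Phi(g)-\Phi(h)\|<\varepsilon$.*

*(b) For every finite $F\subset N$ and $\delta>0$ there is $\varepsilon>0$ such that $\|\Phi(g)-\Phi(h)\|<\varepsilon$ implies $d_F(g,h)<\delta$.*

*Proof.* Take $F_0,\delta_0$ from Lemma 2.3 and put $U=\{g\mid d_{F_0}(g,e)<\delta_0\}$. For each $g\in U$ choose a representative $\theta_g\in\mathrm{Aut}(M)$ with $\rho_{F_0}(\theta_g,\mathrm{id})<\delta_0$. No regularity of this choice is needed.

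Let $(v_k)_{k\ge1}$ be dense in $\mathcal U(N)$ and define $f_k:U\to L^2(M)$ by $f_k(g)=\theta_g(v_k)$. By Lemma 2.3, $f_k$ satisfies the hypothesis of Lemma 2.5 with $d=d_{F_0\cup\{v_k\}}$, $r=\delta_0$ and $\eta=1/4$. Let $\tilde f_k$ be the resulting map, so that $\|\tilde f_k(g)\|_2\le5/4$. Set
$$\Phi(g)=\big(2^{-k}\tilde f_k(g)\big)_{k\ge1}\in\bigoplus_{k\ge1}L^2(M).$$
The maps $\tilde f_k$ are uniformly bounded, and each is Hölder for $d_{F_0\cup\{v_k\}}$. This gives (a).

Given $F$ and $\delta$, take $n$ from Lemma 2.4. If $\|\Phi(g)-\Phi(h)\|<2^{-n-1}$, then for all $k\le n$,
$$\|\theta_g(v_k)-\theta_h(v_k)\|_2\le\tfrac14+\|\tilde f_k(g)-\tilde f_k(h)\|_2+\tfrac14\le1 .$$
Thus $d_F(g,h)<\delta$, which proves (b). $\square$

Uniform continuity on a topological group will always refer to the left uniformity, in which $g$ and $h$ are close when $g^{-1}h$ is near $e$. A *uniform embedding* is an injective map which is uniformly continuous together with its inverse. A topological group is *amenable* if its bounded uniformly continuous functions admit a right invariant mean. It is *unitarily representable* if it is topologically isomorphic to a subgroup of $\mathcal U(\ell^2)$ with the strong topology. Unitary representations are assumed strongly continuous.

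The following averaging argument is that of [AMM85].

**3.2. Lemma.** *Let $\Psi$ be a bounded uniformly continuous map from an amenable topological group $H$ to a Hilbert space. There are a unitary representation $\pi$ of $H$ and a cyclic vector $\xi$ such that*
$$\|\pi(g)\xi-\xi\|\ge\inf_{x\in H}\|\Psi(xg)-\Psi(x)\|,\qquad\forall g\in H .$$

*Proof.* Let $m$ be a right invariant mean. The function $x\mapsto\langle\Psi(xg),\Psi(xh)\rangle$ is bounded and uniformly continuous, so we can define $k(g,h)$ as its mean. The kernel $k$ is positive definite and $k(ag,ah)=k(g,h)$ for all $a\in H$. The GNS construction gives $\pi$ and $\xi$ with
$$\|\pi(g)\xi-\xi\|^2=m\big(x\mapsto\|\Psi(xg)-\Psi(x)\|^2\big).$$
This yields the inequality. The right side tends to $0$ as $g\to e$, so $\pi$ is continuous. $\square$

We next reduce full factors of arbitrary type to the II$_1$ case. We write $\delta_P:\mathbb R\to\mathrm{Out}(P)$ for the modular homomorphism of a factor $P$. Standard facts on the continuous core are taken from [T03, Chapter XII].

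**3.3. Lemma.** *For every full factor $M$ there is a non-Gamma* II$_1$ *factor $Q$ such that $\mathrm{Out}(M)$ is topologically isomorphic to a subgroup of $\mathrm{Out}(Q)$.*

*Proof.* We use three known results.

- There is a full III$_1$ factor $M_0$ for which $\delta_{M_0}$ is a topological embedding [C74].
- If $M$ and $M_0$ are full, then $M\overline\otimes M_0$ is full, and $\mathrm{Out}(M)\times\mathrm{Out}(M_0)\to\mathrm{Out}(M\overline\otimes M_0)$ is a topological embedding [HMV16].
- If $P$ is a full III$_1$ factor and $\delta_P$ is a topological embedding, then the continuous core $\tilde P$ is full [Ma16].

Put $P=M\overline\otimes M_0$. It is of type III$_1$, and $\delta_P=(\delta_M,\delta_{M_0})$ is a topological embedding. Hence $\tilde P=Q\overline\otimes\mathcal B(\ell^2)$ with $Q$ a non-Gamma II$_1$ factor. The trace preserving classes form a closed subgroup of $\mathrm{Out}(\tilde P)$, which we identify with $\mathrm{Out}(Q)$.

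Let $\alpha$ be the dual flow on $\tilde P$, and let $C\subset\mathrm{Out}(Q)$ be the closed subgroup of classes that commute in $\mathrm{Out}(\tilde P)$ with every $\alpha_s$. The canonical extension $\theta\mapsto\tilde\theta$ maps $\mathrm{Aut}(P)$ continuously onto the group of trace preserving automorphisms of $\tilde P$ commuting with $\alpha$. It induces a continuous homomorphism $j:\mathrm{Out}(P)\to C$.

We have $\ker j=\delta_P(\mathbb R)$. Indeed, modular automorphisms extend to the inner automorphisms implemented by the canonical unitaries $\lambda(t)\in\tilde P$. Conversely, if $\tilde\theta=\mathrm{Ad}\,u$, then $\alpha_s(u)\in\mathbb Tu$ for all $s$, so $u\in\mathcal U(P)\lambda(t)$ for some $t$.

The map $j$ is onto. If $\beta$ represents a class in $C$, then $\beta\alpha_s\beta^{-1}=\mathrm{Ad}(w_s)\alpha_s$ for a Borel family of unitaries $w_s$. Since $H^2(\mathbb R,\mathbb T)=0$, we can take $w$ to be an $\alpha$-cocycle. By the Connes–Takesaki stability theorem for trace scaling flows, $w_s=v^*\alpha_s(v)$ for some unitary $v$. Then $\mathrm{Ad}(v)\beta$ commutes with $\alpha$, so it is a canonical extension.

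By the open mapping theorem for Polish groups, $j$ is open. Consider the continuous homomorphism $g\mapsto j(g\otimes\mathrm{id})$ on $\mathrm{Out}(M)$. If $j(g_n\otimes\mathrm{id})\to e$, there are $t_n\in\mathbb R$ with $(g_n\otimes\mathrm{id})\delta_P(t_n)\to e$. Hence $g_n\delta_M(t_n)\to e$ and $\delta_{M_0}(t_n)\to e$. So $t_n\to0$ and $g_n\to e$. Thus the homomorphism is a topological embedding. $\square$

The following examples show the limits of any general obstruction.

**3.4. Proposition.** $1^\circ$ *There is a non-Gamma* II$_1$ *factor $M$ such that $\mathcal U(\ell^2)$ embeds topologically into $\mathrm{Out}(M)$.*

$2^\circ$ *Let $\mathbb F_2\curvearrowright X=[0,1]^{\mathbb F_2}$ be the Bernoulli action. The factor $M=L^\infty(X)\rtimes\mathbb F_2$ is non-Gamma, and $\mathrm{Out}(M)$ contains a non-trivial closed abelian subgroup all of whose unitary representations are trivial.*

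*Proof.* $1^\circ$ The Gaussian construction embeds $\mathcal U(\ell^2)$ topologically into the group of trace preserving automorphisms of an abelian algebra $B$. Let $M=L(\mathbb F_2)*B$ and $\theta_g=\mathrm{id}*g$.

The conjugation representation of $\mathbb F_2$ on $L^2(M)\ominus\mathbb C$ is the sum of $\ell^2(\mathbb F_2\setminus\{e\})$ and a multiple of the regular representation. Non-trivial elements of $\mathbb F_2$ have cyclic centralizers, so this representation has no almost invariant vectors. In particular $M$ is a non-Gamma factor. If $\mathrm{Ad}(u_n)\theta_{g_n}\to\mathrm{id}$, then $u_n$ asymptotically commutes with $\mathbb F_2$, so $\|u_n-\tau(u_n)\|_2\to0$. Hence $\theta_{g_n}\to\mathrm{id}$ and $g_n\to e$.

$2^\circ$ The conjugation representation of $\mathbb F_2$ on $L^2(M)\ominus\mathbb C$ is a sum of representations induced from cyclic or trivial subgroups. So $M$ is non-Gamma.

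Let $a,b$ be the free generators and $E=X\times\{a,b\}$. View $(x,s)\in E$ as an edge joining $x$ to $s^{-1}x$. On the free part of the action, this graph is a forest. For $c\in L^0(E,\mathbb T)$, let $\theta_c$ be the automorphism that fixes $L^\infty(X)$ and sends $u_s$ to $c(\cdot,s)u_s$, for $s=a,b$. The map $c\mapsto\theta_c$ is a continuous homomorphism. Let $H$ be the closure of its image in $\mathrm{Out}(M)$. For $f\in L^0(X,\mathbb T)$ we have
$$\mathrm{Ad}\,f=\theta_{\partial f},\qquad\text{where }\ \partial f(x,s)=f(x)\overline{f(s^{-1}x)} .$$

The group $H$ is non-trivial. Take $c=-1$ on $X\times\{a\}$ and $c=1$ on $X\times\{b\}$. A unitary implementing $\theta_c$ would lie in $L^\infty(X)$ and be $b$-invariant. It would then be scalar, which is impossible.

A unitary representation of $H$ gives one of $L^0(E,\mathbb T)$ that is trivial on all $\partial f$. By Solecki's theorem [S14], every separable unitary representation of $L^0(E,\mathbb T)$ is a direct sum of a trivial representation and of representations on spaces $L^2(E^n,\nu)$ of the following form. The element $c$ acts as multiplication by $\prod_ic(e_i)^{k_i}$, the $k_i$ are non-zero integers, the marginals of the finite measure $\nu$ are absolutely continuous, and $e_1,\dots,e_n$ are distinct $\nu$-almost everywhere.

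Suppose such a summand occurs with $\nu\ne0$. Take $f=\exp(i1_Y)$, with $Y$ in a countable algebra of Borel sets separating the points of $X$. Triviality on these $\partial f$ shows that, $\nu$-almost everywhere, the chain $\sum_ik_ie_i$ has zero boundary. But a non-zero finite chain in a forest has non-zero boundary, as one sees at a leaf of its support. So every cyclic representation of $H$ is trivial, and the statement follows. $\square$

## 4. Obstructions and an answer to the realization question

**4.1. Theorem.** *Let $M$ be a full factor. Then $\mathrm{Out}(M)$ has a neighborhood $U$ of the identity which embeds uniformly into a Hilbert space. Moreover, every amenable subgroup contained in $U$ is unitarily representable.*

*Proof.* By Lemma 3.3 we may assume that $M$ is a non-Gamma II$_1$ factor. Apply Proposition 3.1 with $N=M$. By Lemma 2.2, properties (a) and (b) say that $\Phi$ is a uniform embedding of $U$.

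If $H\subset U$ is an amenable subgroup, apply Lemma 3.2 to $\Phi|_H$. The representation $\pi$ is separable, because $H$ is. If $\pi(g_n)\xi\to\xi$, there are $x_n\in H$ with $\|\Phi(x_ng_n)-\Phi(x_n)\|\to0$. By (b) and left invariance, $g_n\to e$. So $\pi$ is a topological embedding. $\square$

One cannot take $U=\mathrm{Out}(M)$ in general. The subgroup in 3.4.$2^\circ$ is amenable, and by Lemma 3.2 it has no bounded uniform embedding into a Hilbert space.

In the next two theorems, $\mathcal G$ denotes either $\mathrm{Out}(M)$ with $M$ a full factor, or $\mathcal G(M)$ with $M$ a spectral gap limit. By Lemma 3.3, it suffices to treat the second case. We fix subfactors $N_n\nearrow M$ as in 2.1.

**4.2. Theorem.** *Let $Z$ be a real Banach space whose additive group embeds topologically into $\mathcal G$. Then $Z$ does not contain the spaces $\ell_\infty^k$ uniformly, that is, $Z$ has finite cotype. In particular, neither $c_0$ nor $C[0,1]$ is topologically isomorphic to $\mathrm{Out}(M)$ for any factor $M$.*

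*Proof.* View $Z$ as a subgroup of $\mathcal G(M)$. By Lemma 2.2 there are $n$, a finite set $F\subset N_n$ and $\delta>0$ such that $d_F(z,0)<\delta$ implies $\|z\|<1$, for $z\in Z$. By invariance, $d_F(qz,0)\le q\,d_F(z,0)$ for all integers $q\ge1$. Hence $d_F(z,z')<\delta/q$ implies $\|z-z'\|<1/q$.

Apply Proposition 3.1 to $N_n\subset M$. The set $U$ contains a ball $B$ of $Z$. By (a), (b) and the previous estimate, $\Phi|_B$ is a uniform embedding for the norm. Let $R=\sup\|\Phi\|$.

The conclusion now follows from Enflo's theorem [E69], for which we include a short proof. Assume that $Z$ contains the $\ell^k_\infty$ uniformly. Embed the torus $(\mathbb R/2\pi\mathbb Z)^k$ into $\ell_\infty^{2k}$ by $t\mapsto(\cos t_j,\sin t_j)_j$, rescale it into $B$, and compose with $\Phi$. We obtain continuous maps $f=f_k$, and constants $c,\eta>0$ independent of $k$, such that
$$\|f(t+\pi e_j)-f(t)\|^2\ge c,\qquad\|f(t+s)-f(t)\|^2\le c/16\quad\text{if }\|s\|_\infty\le\eta .$$
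Put $a_m=\|\hat f(m)\|^2$ for $m\in\mathbb Z^k$. Then $\sum_m a_m\le R^2$ and
$$\int\|f(t+s)-f(t)\|^2\,dt=2\sum_ma_m\big(1-\cos\langle m,s\rangle\big).$$
The average of $\cos\langle m,s\rangle$ over $s\in[-\eta,\eta]^k$ is $\prod_j\frac{\sin\eta m_j}{\eta m_j}$. There is $l$, depending only on $\eta$, such that this is at most $1/2$ whenever $m$ has at least $l$ non-zero entries. The sum of the $a_m$ over such $m$ is therefore at most $c/16$.

Taking $s=\pi e_j$ gives $c\le4\sum_{m_j\ne0}a_m$. Averaging over $j$, we get
$$c\le c/4+4lR^2/k,$$
which fails for large $k$.

For the last assertion, note that if $\mathrm{Out}(M)$ is Hausdorff then $M$ is full. $\square$

Let $\mathfrak H=\mathrm{Homeo}_+[0,1]$, with the topology of uniform convergence. We use three facts about this Polish group. It is amenable [Pe98]. All its unitary representations are trivial [Me01]. Every homomorphism from $\mathfrak H$ to a separable topological group is continuous [RS07].

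**4.3. Theorem.** *Every group homomorphism $\kappa:\mathfrak H\to\mathcal G$ is trivial.*

*Proof.* By [RS07], $\kappa$ is continuous. Fix $n$, and take $U,\Phi$ from Proposition 3.1 applied to $N_n\subset M$. By left invariance of the $d_F$, the set
$$L_n=\{g\in\mathfrak H\mid d_F(\kappa(g),e)=0\text{ for all finite }F\subset N_n\}$$
is a subgroup. We show that $L_n=\mathfrak H$.

For a closed interval $I\subset[0,1]$, let $\mathfrak H_I\simeq\mathfrak H$ be the subgroup of elements supported in $I$. By continuity, there is an integer $m$ such that $\kappa(\mathfrak H_I)\subset U$ whenever $I$ has length at most $1/m$. For such $I$, apply Lemma 3.2 to $\Phi\circ\kappa$ on $\mathfrak H_I$. The resulting representation is trivial, so
$$\inf_{x\in\mathfrak H_I}\|\Phi(\kappa(xg))-\Phi(\kappa(x))\|=0,\qquad\forall g\in\mathfrak H_I .$$
By 3.1(b) and left invariance, $\mathfrak H_I\subset L_n$.

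Now let $g\in\mathfrak H$ satisfy $\sup_t|g(t)-t|<1/(2m)$. There is a product $h$ of elements supported in the intervals $[\frac{2i-1}{2m},\frac{2i+1}{2m}]$, $0<i<m$, such that $h(i/m)=g(i/m)$ for all $i$. Then $h^{-1}g$ is a product of elements supported in the intervals $[\frac im,\frac{i+1}m]$. So $g\in L_n$. Thus $L_n$ is open, and it equals $\mathfrak H$ because $\mathfrak H$ is connected.

This holds for every $n$. Since $\bigcup_nN_n$ is $\|\cdot\|_2$-dense in $M$, Lemma 2.2 shows that $\kappa$ is trivial. $\square$

In particular, the outer automorphism group of a full factor contains no copy of the homeomorphism group of a manifold of positive dimension, and no universal Polish group.

**4.4. Corollary.** *There is no factor $M$ with separable predual such that $\mathrm{Out}(M)$ is isomorphic to $\mathrm{Homeo}_+[0,1]$ as an abstract group.*

*Proof.* Assume $\mathrm{Out}(M)\simeq\mathfrak H$. By Theorem 4.3, $M$ is not full. If $M$ were of type III, then $\delta_M(\mathbb R)$ would be a non-trivial central subgroup of $\mathrm{Out}(M)$ [C73], whereas $\mathfrak H$ has trivial center. So $M$ is $Q$ or $Q\overline\otimes\mathcal B(\ell^2)$, where $Q$ is a II$_1$ factor with property Gamma, and $\mathrm{Out}(Q)\subset\mathrm{Out}(M)$. Since $\mathfrak H$ is torsion free, it suffices to find an element of order two in $\mathrm{Out}(Q)$.

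Let $(x_k)$ be $\|\cdot\|_2$-dense in the unit ball of $Q$. By [Di69], $Q$ has central sequences of projections of trace $1/2$. A projection that almost commutes with a given finite dimensional abelian algebra is close to one that commutes with it. So we can choose, recursively, mutually commuting self-adjoint unitaries $s_n\in Q$ with
$$|\tau(s_n)|\le1/2,\qquad\|[s_n,x_k]\|_2\le2^{-n}\quad\text{for }k\le n .$$
For $a$ in the compact group $K=(\mathbb Z/2\mathbb Z)^{\mathbb N}$, the automorphisms $\mathrm{Ad}(s_1^{a_1}\cdots s_n^{a_n})$ converge pointwise, uniformly in $a$. Their limits $\beta_a$ satisfy $\beta_a\beta_b=\beta_{a+b}$. So $\beta:K\to\mathrm{Aut}(Q)$ is a continuous homomorphism.

If all $\beta_a$ were inner, $\beta$ would lift to a homomorphism $K\to\mathcal U(Q)/\mathbb T$ with closed graph. Both groups being Polish, this lift would be continuous. But the $n$-th basis vector of $K$ tends to $0$, while its image $s_n$ stays away from the scalars. Hence some $\beta_a$ is outer, and its class has order two. $\square$

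For infinite powers of amenable groups, the obstruction to embedding is the only one.

**4.5. Corollary.** *Let $G$ be an amenable Polish group. Then $G^{\mathbb N}$ embeds topologically into $\mathrm{Out}(M)$ for some full factor $M$ if and only if $G$ is unitarily representable.*

*Proof.* Every neighborhood of the identity in $G^{\mathbb N}$ contains one of the coordinate copies of $G$. So the condition is necessary by Theorem 4.1. Conversely, if $G$ is unitarily representable then so is $G^{\mathbb N}$, and 3.4.$1^\circ$ applies. $\square$

For instance, $(\ell_p)^{\mathbb N}$ does not embed if $2<p<\infty$, since $\ell_p$ is then not unitarily representable (see [AMM85]). Also, if $H$ is the group in 3.4.$2^\circ$, then $H$ embeds into the outer automorphism group of a full factor, while $H^{\mathbb N}$ embeds into none.

These results do not give a complete list of the groups $\mathrm{Out}(M)$. We do not know whether every Polish group satisfying the conclusion of Theorem 4.1 embeds into some $\mathrm{Out}(M)$ with $M$ full, even in the case of $\ell_p$ with $p>2$.
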